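\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vG}{\varGamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}

\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\LIM}{LIM}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Spectral multiplicity via renormalisation]
{Spectral multiplicity of primitive inflation rules:\\[2mm]
Irreducible rules have simple spectrum}
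\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tiling flow of a primitive aperiodic inflation rule on the line, with $n$ prototiles and a multiplier of algebraic degree $d$, has spectral multiplicity at most $\max(1,n-d)$. In particular, every primitive substitution with irreducible characteristic polynomial has simple spectrum. This holds for the subshift and for every choice of tile lengths, and the spectrum is singular. In the irreducible non-Pisot case with natural lengths, a single diffraction measure is therefore a complete unitary invariant of the flow. We also show that every primitive aperiodic inflation flow is a finite-to-one extension of a flow with simple singular spectrum. The proofs rest on the structure of the positive semi-definite solutions of the transposed renormalisation relations for the pair correlations.
\end{abstract}

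\maketitle

\section{Introduction}

The spectrum of a dynamical system consists of a maximal spectral type and a multiplicity function. For substitutions of constant length, both have been studied in depth \cite{Dek,Q,Bart}. The Thue--Morse system has simple spectrum \cite{dJ}, for instance, while the Rudin--Shapiro system has a Lebesgue component of multiplicity two \cite{Q}. To get beyond constant length, Baake and G\"ahler \cite{BG} introduced exact renormalisation relations for the pair correlations of an inflation tiling. The Fourier transform of these relations is a matrix cocycle, and estimates of its Lyapunov exponents have since given singularity of the spectrum for various families \cite{BFGR,BGM,BS20,BS22,RS}. We refer to \cite{BS23} for a survey.

These results concern the spectral type. On the multiplicity, the general information is still the classical bound by the number $n$ of letters, which comes from finite rank \cite{Chacon,Q}. As for interval exchanges \cite{Os}, it can be lowered to $n-1$, and this settles binary alphabets. For larger alphabets, we know of proofs of simple spectrum only when the spectrum is pure point or the system has some special structure, such as rank one or a suitable group extension. The question matters for diffraction theory. Dworkin's argument \cite{Dw,DM,BLvE} identifies the $L^2$-space of a diffraction measure with one cyclic subspace of the $L^2$-space of the hull, so a diffraction measure can describe the entire unitary representation only if the spectrum is simple.

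We show that the multiplicity is controlled by the arithmetic of the inflation multiplier $\lambda$. If $d$ is the degree of $\lambda$ over $\QQ$, every primitive aperiodic inflation rule on the line satisfies
\[
   \text{spectral multiplicity}\;\le\;\max(1,\,n-d),
\]
and its absolutely continuous part has multiplicity at most $n-d$ (Theorem~\ref{thm:main}). Call a substitution \emph{irreducible} if its characteristic polynomial is irreducible over $\QQ$, which means $n=d$. We obtain that \emph{every irreducible primitive substitution has simple and singular spectrum}, both in the symbolic picture and for arbitrary tile lengths (Corollary~\ref{coro:irred}). For a Pisot--Vijayaraghavan (PV) multiplier, this is in line with the Pisot substitution conjecture \cite{ABBLS}. Our main interest lies with all other multipliers, Salem numbers included, for which the flow with natural lengths is weakly mixing. For these, Dworkin's isometry is onto for almost all choices of weights (Corollary~\ref{coro:dworkin}). Finally, for reducible rules, overlap coincidence implies simple singular spectrum whatever the multiplier, and such a spectrum is always present on a finite-to-one factor (Theorem~\ref{thm:factor}).

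To prove this, we attach to each observable the limit of its correlations on pairs of large supertiles. The limit solves the transpose of the renormalisation relations of \cite{BG}. For non-PV multipliers, infinitely many overlaps are coupled in these relations, and the main step is to show that positive semi-definite solutions are nevertheless rigid. This leads to a dichotomy. Either a solution is dominated by its positive part, and an averaging argument gives multiplicity one, or it satisfies $d$ independent linear relations, which remove $d$ of the $n$ possible dimensions. Overlaps are taken from Solomyak \cite{Sol}. Our stacks are modelled on the coincidence rank of Barge and Kwapisz \cite{BK} and on Barge's quotient construction \cite{Barge}, and multiplicities are estimated in the manner of Chacon \cite{Chacon}.

Section~\ref{sec:prelim} fixes the setting, and Section~\ref{sec:overlaps} contains the finiteness results for overlaps. The renormalisation relations are analysed in Section~\ref{sec:kernels}, and the spectral conclusions are drawn in Section~\ref{sec:spec}.

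\section{Preliminaries}\label{sec:prelim}

Let $\varrho$ be a primitive aperiodic substitution on $n$ letters, with substitution matrix $M$ and Perron--Frobenius eigenvalue $\lambda$ of degree $d$. Integers $\ge2$ count as PV numbers. The natural lengths $\ell_a\in\QQ(\lambda)$ form a positive left eigenvector of $M$, and the densities $v_a$ form a right eigenvector with $\sum_a v_a\ell_a=1$. The $\ell_a$ span $\QQ(\lambda)$ over $\QQ$. We set $\ell_*=\min_a\ell_a$.

A \emph{tile} $e=(a,y)$ has type $a$ and support $I_e=[y,y+\ell_a)$. Its inflation $\varrho e$ is a patch with support $\lambda I_e$. The hull $\Omega$ has finite local complexity and is strictly ergodic under translations. By recognisability \cite{Mosse}, the inflation is a homeomorphism of $\Omega$, and it preserves the invariant measure. See \cite{TAO,Q,Sol} for these facts.

We call positive lengths $s_a$ \emph{admissible} if $s_a=s(\ell_a)$ for some $\QQ$-linear map $s\colon\QQ(\lambda)\to\RR$. The natural lengths are always admissible. If $\varrho$ is irreducible, the $\ell_a$ form a basis of $\QQ(\lambda)$, and all positive lengths are admissible. After a change of scale, we may assume $\sum_a v_as_a=1$. The Perron--Frobenius theorem then gives
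\begin{equation}\label{eq:scale}
   \lambda^{-m}s(\lambda^m y)\longrightarrow y
   \qquad\text{as } m\to\infty,\text{ for all } y\in\QQ(\lambda).
\end{equation}
The hull with lengths $s_a$ is denoted by $\Omega_s$, and $U_tf(\omega)=f(\omega+t)$ is the unitary group on $L^2(\Omega_s)$.

Passing to a power of $\varrho$ changes neither the hulls nor $\QQ(\lambda)$, because $\lambda$ exceeds all its other conjugates in modulus. We may thus fix a tiling $T\in\Omega$ with $\varrho T=T$ and a vertex at $0$. A number $z$ is a \emph{return vector} if $T$ and $T+z$ have a tile in common. The return vectors generate a finitely generated group $\vG\subset\QQ(\lambda)$ with $\lambda\vG\subset\vG$. Choose a tile $e_a\in T$ of each type, and put
\[
   E=\{e_a+z \mid a \text{ a letter},\ z\in\vG\},\qquad
   Y=\{S\in\Omega\mid S\subset E\}.
\]
Then $E$ is the union of the tilings $T+z$ with $z\in\vG$, and $\varrho Y\subset Y$. A tiling in $\Omega$ that contains one tile of $E$ belongs to $Y$. Hence the sets $\{S\in Y\mid e_a\in S\}$ are compact.

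A unitary group has multiplicity at least $k$ if and only if there are unit vectors $f_1,\dots,f_k$ with the same spectral measure and mutually orthogonal cyclic subspaces. We call such vectors a \emph{$k$-frame}. The following is a form of Chacon's lemma \cite{Chacon}.

\begin{lemma}\label{lem:chacon}
Let $h_1,\dots,h_k$ have the same spectral measure and mutually orthogonal cyclic subspaces, and let $Z$ be the closed sum of $q$ cyclic subspaces. Then
\[
   \sum_i\dist(h_i,Z)^2\;\ge\;\Bigl(1-\frac qk\Bigr)\sum_i\|h_i\|^2 .
\]
\end{lemma}

\begin{proof}
In almost every fibre of the spectral representation, the $h_i$ are orthogonal vectors of equal length, and the projection $P_Z$ onto $Z$ has rank at most $q$. Integration gives $\sum_i\|P_Zh_i\|^2\le q\|h_1\|^2$.
\end{proof}

\section{Overlaps and stacks}\label{sec:overlaps}

An \emph{overlap} $[e,e']$ is the translation class of a pair of tiles with $I_e\cap I_{e'}\ne\varnothing$, and its \emph{length} is that of this intersection. The tiles need not lie in $E$. The \emph{children} of $[e,e']$ are the overlaps between $\varrho e$ and $\varrho e'$, and descendants are defined by iteration. There is a finite set $\Xi\subset\vG$ such that every child of $[e_a,e_b+t]$ has the form
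\begin{equation}\label{eq:child}
   [e_{a'},e_{b'}+\lambda t+u]\qquad\text{with } u\in\Xi .
\end{equation}
We call an overlap \emph{tame} if it has finitely many descendants. For any two tilings, every interval of length $\ell_*$ meets an overlap of length at least $\ell_*/3$ between them. By finite local complexity, each overlap between the two tilings is determined, up to finitely many choices, by a nearby overlap of at least this length.

\begin{lemma}\label{lem:tame}
If $\lambda$ is not a PV number and $\eta>0$, there are only finitely many tame overlaps of length at least $\eta$.
\end{lemma}

\begin{proof}
Suppose otherwise. Choose $j_0$ such that every interval of length $\lambda^{j_0}\eta/2$ in a legal patch contains a copy of each legal patch of three consecutive tiles. There are tame overlaps $[e,e']$ and $[e,e'+t_0]$ with $t_0\ne0$ so small that the three tiles share an interval of length $\eta/2$, and that $t=\lambda^{j_0}t_0$ satisfies $|t|<\ell_*$. Every overlap between $T$ and $T+t$ then occurs between $\varrho^{j_0}e'$ and $\varrho^{j_0}e'+t$ within the support of $\varrho^{j_0}e$. The displacement in any of its descendants is a difference of displacements in descendants of the two tame overlaps. So, only finitely many overlaps occur between $T$ and $T+\lambda^jt$, for all $j\ge0$ together.

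Let $y\mapsto y^\star$ be an embedding of $\QQ(\lambda)$ into $\CC$ with $\lambda^\star\ne\lambda$ and $|\lambda^\star|\ge1$. Let $g(\omega)=\ell_a^\star/\ell_a$ when the origin lies in a tile of type $a$ of $\omega\in\Omega$. The mean of $g$ is $\sum_av_a\ell_a^\star$, which vanishes because $(\ell_a^\star)$ is a left eigenvector for $\lambda^\star$. Put $g_y(\omega)=\int_0^yg(\omega-x)\dd x$. If $p(x)$ is the left endpoint of the tile of $T$ that contains $x$, we have
\[
   g_y(T-x)=\bigl(p(x+y)-p(x)\bigr)^{\star}+O(1).
\]
For $y=\lambda^jt$ with $j\geq 0$, the numbers $p(x+y)-p(x)-y$ lie in a fixed finite set. The oscillation of $g_{\lambda^jt}$ is therefore bounded uniformly in $j$. As the mean is zero, the functions themselves are uniformly bounded, which is trivially true for $j<0$ as well. With $\sigma_g$ the spectral measure of $g$ and $\dd\mu(k)=(\pi k)^{-2}\dd\sigma_g(k)$ on $\RR\setminus\{0\}$, this gives
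\begin{equation}\label{eq:upper}
   \int\sin^2(\pi k\lambda^jt)\dd\mu(k)=\|g_{\lambda^jt}\|^2\le C
   \qquad\text{for all } j\in\ZZ .
\end{equation}
In particular, the shells $\{\lambda^j\le|k|<\lambda^{j+1}\}$ have uniformly bounded $\mu$-mass.

Next, fix a return vector $z\ne0$, set $b=\ell_*/2$, and consider
\[
   \frac1b\int_0^b\bigl(g_{\lambda^j(y+z)}-g_{\lambda^jy}\bigr)\dd y
   \qquad\text{for } j\ge0 .
\]
This function takes the value $(\lambda^jz)^\star$ at $\varrho^j\omega$ whenever $[0,b]$ lies in a tile $e\in\omega$ with $e+z\in\omega$. That event has a positive probability which does not depend on $j$. Computing the norm spectrally, we find
\begin{equation}\label{eq:lower}
   \int h(\lambda^jk)\dd\mu(k)\ge c_0>0,
   \qquad\text{where } h(k)=\sinc^2(\pi bk)\sin^2(\pi zk).
\end{equation}

Let $\mu_\infty$ be a vague limit point, on $\RR\setminus\{0\}$, of the Ces\`aro averages of the images of $\mu$ under $k\mapsto\lambda^jk$ with $j\ge0$. By the bound on the shells, it exists and is invariant under $k\mapsto\lambda k$. Since $h(k)=O(\min(k^2,k^{-2}))$, the same bound and \eqref{eq:lower} show that $\mu_\infty\ne0$. Now \eqref{eq:upper} implies
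\[
   \int_{1\le|k|<\lambda}\ \sum_{j\in\ZZ}\sin^2(\pi k\lambda^jt)\dd\mu_\infty(k)
   =\int\sin^2(\pi kt)\dd\mu_\infty(k)\le C .
\]
Thus $\sum_{j\ge0}\sin^2(\pi\theta\lambda^j)<\infty$ for some $\theta\ne0$. By Pisot's theorem \cite[Ch.~I]{Salem}, this forces $\lambda$ to be a PV number, which is a contradiction.
\end{proof}

Tameness will be verified with the following observation.

\begin{lemma}\label{lem:expand}
Let $\Delta\subset\RR$ be bounded, with finitely many accumulation points. From any given point of $\Delta$, only finitely many points can be reached by steps $t\mapsto\lambda t+u$ with $u\in\Xi$ that stay in $\Delta$.
\end{lemma}

\begin{proof}
We may assume that the set $\Delta'$ of accumulation points is non-empty. Put $h(t)=\dist(t,\Delta')$, and choose $\eta>0$ such that distinct points of $\Delta'\cup(\lambda\Delta'+\Xi)$ are more than $2\lambda\eta$ apart. If $h(t)<\eta$, then $h(\lambda t+u)$ either equals $\lambda h(t)$ or exceeds $\eta$. The points of $\Delta$ with $h\ge\eta$ are finite in number, and so are their immediate successors. Hence the positive values of $h$ at reachable points are bounded below, which proves the claim.
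\end{proof}

A \emph{trap} is a non-empty finite set of overlaps of tiles from $E$ that contains all children of its members, and in which every member descends from every other. The \emph{coincidences} $[e,e]$ form a trap, and distinct traps are disjoint.

\begin{lemma}\label{lem:traps}
There are finitely many traps. If $\lambda$ is a PV number, every overlap of tiles from $E$ is tame.
\end{lemma}

\begin{proof}
Each trap contains a tame overlap of length at least $\ell_*/3$, so Lemma~\ref{lem:tame} covers the non-PV case. In the PV case, the maps $t\mapsto\lambda t+u$ in \eqref{eq:child} contract all other conjugates of $t\in\vG$. These conjugates remain bounded along the descendants of any overlap, and they are bounded by a universal constant on traps. Since $t$ itself is bounded and the Minkowski embedding of $\vG$ is discrete, both claims follow.
\end{proof}

A \emph{stack} is a set $\sigma\subset E$ of tiles with a common point, any two of which form an overlap in a trap, and whose cardinality is the largest possible. We denote this cardinality by $r$, and the common interval of the tiles by $J_\sigma$. By Lemma~\ref{lem:traps}, $r$ is finite, and there are finitely many stacks modulo $\vG$. One has $r=1$ precisely when the coincidences form the only trap. We call this \emph{overlap coincidence}. For PV multipliers, it is the condition from \cite{Sol}.

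For $x\in I_e$, let $e^m(x)$ be the tile of $\varrho^me$ that contains $\lambda^mx$. If $\sigma$ is a stack and $x\in J_\sigma$, then $\{e^m(x)\mid e\in\sigma\}$ is again a stack, since no trap can be left. We say that it \emph{occurs} in $\varrho^m\sigma$.

\begin{lemma}\label{lem:returns}
There are stacks $\sigma$ and $\sigma_0$, an integer $j\ge1$, and rationally independent positive numbers $z_1,\dots,z_d\in\vG$ such that $\sigma_0$ and all $\sigma_0+z_i$ occur in $\varrho^j\sigma$.
\end{lemma}

\begin{proof}
Restrict the inflation of stacks modulo $\vG$ to a closed communicating class. Its matrix is non-negative and irreducible, and the lengths $|J_\sigma|$ form a positive eigenvector for $\lambda>1$. The diagonal entries of its powers are thus unbounded. So there are $\sigma$ and $p$ such that two translates $\sigma+y$ and $\sigma+y+z$, with $z>0$, occur in $\varrho^p\sigma$. By iteration, $\varrho^{pd}\sigma$ contains a translate $\sigma_0$ of $\sigma$ together with $\sigma_0+\lambda^{p(i-1)}z$ for $1\le i\le d$. These shifts are independent because $\lambda^p$ has degree $d$.
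\end{proof}

Let $E_x=\{e\in E\mid x\in I_e\}$. For $e,e'\in E_x$, we write $e\sim_xe'$ if the sequence $[e^m(x),e'^m(x)]$ takes finitely many values, and $e\approx_xe'$ if it reaches a coincidence. Both are equivalence relations. A class of $\approx_x$ is a \emph{germ}, and the germs within one class of $\sim_x$ form a \emph{cluster}.

When $x$ is uniformly distributed in $I_e\cap I_{e'}$, the sequence of overlaps is a Markov chain with countably many states. So, for almost every $x$, one has $e\sim_xe'$ if and only if the sequence enters a trap. Consequently, for almost every $x$, each cluster has at most $r$ germs. For almost every $x\in J_\sigma$, the tiles of a stack $\sigma$ represent all germs of one cluster, each exactly once.

\section{Renormalisation kernels}\label{sec:kernels}

\subsection{General setup}

A \emph{kernel} is a positive semi-definite function $\kappa\colon E\times E\to\CC$ that is invariant under simultaneous translations by $\vG$, vanishes when $I_e\cap I_{e'}=\varnothing$, and satisfies
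\begin{equation}\label{eq:reno}
   \kappa(e,e')=\frac1\lambda\sum_{c\in\varrho e}\ \sum_{c'\in\varrho e'}\kappa(c,c').
\end{equation}
The relations of \cite{BG} express the frequency of a pair of tiles through those of its possible parents, and \eqref{eq:reno} is the transposed system. One kernel is $\kappa_0(e,e')=|I_e\cap I_{e'}|$. The diagonal values of any kernel satisfy the left eigenvector equation of $M$ for $\lambda$, so $\kappa(e,e)=\alpha|I_e|$ for some $\alpha\ge0$.

Realise $\kappa$ as the Gram matrix of vectors $\xi_e$. On their closed span, we have unitary operators $\tau_z$ for $z\in\vG$ and, by \eqref{eq:reno}, an isometry $D$, defined by
\[
   \tau_z\xi_e=\xi_{e+z}\qquad\text{and}\qquad
   D\xi_e=\lambda^{-1/2}\sum_{c\in\varrho e}\xi_c .
\]
They satisfy $D\tau_z=\tau_{\lambda z}D$. Let $\cH$ be the separable Hilbert space of the minimal unitary extension of $D$. The $\tau_z$ extend to $\cH$ via $\tau_zD^{-j}=D^{-j}\tau_{\lambda^jz}$.

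Attach the vector $\lambda^{-j/2}D^{-j}\xi_e$ to the interval $\lambda^{-j}I_e$. These vectors span $\cH$ and are additive under subdivision. Their squared norm is $\alpha$ times the length, and they are orthogonal for disjoint intervals. Let $P(J)$ be the projection onto the closed span of the vectors attached to subintervals of an interval $J$. It acts on a spanning vector by subdividing it more and more finely and keeping the pieces inside $J$. Hence $P$ extends to an absolutely continuous projection-valued measure, with
\[
   \tau_zP(J)=P(J+z)\tau_z\qquad\text{and}\qquad DP(J)=P(\lambda J)D .
\]
For a locally finite formal sum $S=\sum_eS_e\,e$ of tiles from $E$, such as a tiling in $Y$, and a bounded interval $J$, we write $\xi_S(J)=\sum_eS_eP(J)\xi_e$. For finite sums, $\xi_S=\sum_eS_e\xi_e$.

Let $K_x(e,e')$ be the density of the measure $J\mapsto\langle P(J)\xi_e,\xi_{e'}\rangle$. It depends linearly on $\kappa$. For almost every $x$, the function $K_x$ is positive semi-definite on $E_x$ with diagonal $\alpha$, and
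\begin{equation}\label{eq:density}
   K_x(e,e')=K_{x+z}(e+z,e'+z)=K_{\lambda x}\bigl(e^1(x),e'^1(x)\bigr)
   \qquad\text{for } z\in\vG .
\end{equation}
In particular, $K_x(e,e')$ only depends on the germs of $e$ and $e'$.

\subsection{Rigidity}

Let $\cS$ be the closure of $\{(z,\tau_z)\mid z\in\vG\}$ in the product of $\RR$ with the unit ball of operators on $\cH$, where the latter carries the weak operator topology. For $(t,\chi)\in\cS$, the operator $\chi$ lies in the commutative von Neumann algebra generated by the $\tau_z$, and $\chi P(J)=P(J+t)\chi$. The inflated element $(\lambda t,D\chi D^{-1})$ lies in $\cS$ as well. For any bounded operator $\chi$, put
\[
   N(\chi)=\sum_av_a\|\chi\xi_{e_a}\|^2 .
\]
If $(t,\chi)\in\cS$, the images of vectors with disjoint supports are orthogonal, so
\[
   \|\chi\xi_{e_a}\|^2=\frac1\lambda\sum_bM_{ba}\|D\chi D^{-1}\xi_{e_b}\|^2 .
\]
Since $Mv=\lambda v$, this gives $N(D\chi D^{-1})=N(\chi)\le\alpha$.

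We call $\kappa$ \emph{reduced} if $\kappa-c\kappa_0$ is not positive semi-definite for any $c>0$.

\begin{lemma}\label{lem:discrete}
Let $\lambda$ be irrational and $\kappa$ be reduced. For each $\eps>0$, there is a $\delta>0$ such that $N(\chi-\chi')\ge\delta$ whenever $(t,\chi),(t',\chi')\in\cS$ satisfy $0<|t-t'|<\delta$ and $N(\chi')\ge\eps$.
\end{lemma}

\begin{proof}
Otherwise, there are sequences in $\cS$ with $0\ne t_i-t_i'\to0$, $N(\chi_i')\ge\eps$ and $N(\chi_i-\chi_i')\to0$. Inflate both elements $j_i$ times and keep their names, where $j_i\to\infty$ is chosen such that the new difference $u_i=t_i-t_i'$ satisfies $\ell_*/(2\lambda)\le|u_i|\le\ell_*/2$. We may assume $u_i\to u$. We still have $N(\chi_i')\ge\eps$, and
\[
   \|(\chi_i-\chi_i')\xi_{W_i}\|^2=o(\lambda^{j_i})
   \qquad\text{for } W_i=\varrho^{j_i}e_a .
\]

Fix a bounded interval $J$. Since patch frequencies are positive, there are at least $\mathrm{const}\cdot\lambda^{j_i}$ elements $z\in\vG$, with disjoint intervals $J+z$, such that $W_i$ agrees with $T+z$ on the $\ell_*$-neighbourhood of $J+z$. For each of them,
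\[
   P(J+z+t_i)(\chi_i-\chi_i')\xi_{W_i}
   =\tau_z\bigl(\chi_i\xi_T(J)-\chi_i'\xi_T(J+u_i)\bigr).
\]
These vectors are orthogonal and have equal norms. As $\xi_T(J+u_i)\to\xi_T(J+u)$, we obtain
\begin{equation}\label{eq:slide}
   \|\chi_i\xi_T(J)-\chi_i'\xi_T(J+u)\|\longrightarrow0
   \qquad\text{for every bounded interval } J .
\end{equation}

Now let $z$ be a return vector, and put $\zeta(J)=\xi_T(J)-\xi_{T+z}(J)$. All operators involved commute. So \eqref{eq:slide} also holds for $\zeta$, and iteration gives
\[
   \|\chi_i^k\zeta(J)-(\chi_i')^k\zeta(J+ku)\|\longrightarrow0
   \qquad\text{for each } k\ge1 .
\]
If $J$ lies in a common tile of $T$ and $T+z$, then $\zeta(J)=0$, whence $(\chi_i')^k\zeta(J+ku)\to0$. A normal operator satisfies $\|\chi w\|^k\le\|\chi^kw\|\,\|w\|^{k-1}$, so even $\chi_i'\zeta(J+ku)\to0$. Common tiles are relatively dense and longer than $|u|$. Every bounded interval is therefore a finite disjoint union of such intervals $J+ku$, and
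\begin{equation}\label{eq:flat}
   \bigl\|\chi_i'\bigl(\xi_T(J)-\xi_{T+z}(J)\bigr)\bigr\|\longrightarrow0
   \qquad\text{for every bounded interval } J .
\end{equation}
The $z\in\vG$ with this property form a group, so \eqref{eq:flat} holds for all $z\in\vG$.

Let $X$ be a weak limit point of $(\chi_i')^*\chi_i'$. Then $0\le X\le1$, and $X$ commutes with $P$ and with all $\tau_z$. By \eqref{eq:flat}, the measure $J\mapsto\langle X\xi_T(J),\xi_T(J)\rangle$ is invariant under the dense group $\vG$. It is thus $c$ times Lebesgue measure. Again by \eqref{eq:flat}, we get $\langle X\xi_e,\xi_{e'}\rangle=c\kappa_0(e,e')$ for all $e,e'\in E$, and $N(\chi_i')\ge\eps$ gives $c\ge\eps$. Since $1-X\ge0$, the function $\kappa-c\kappa_0$ is positive semi-definite, which contradicts the assumption.
\end{proof}

\begin{prop}\label{prop:rigid}
For every kernel $\kappa$, there is a $c\ge0$ such that $\kappa-c\kappa_0$ is a kernel and, for almost every $x$, one has $K_x(e,e')=c$ for all $e,e'\in E_x$ with $e\not\sim_xe'$.
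\end{prop}

\begin{proof}
In the PV case, there are no such pairs by Lemma~\ref{lem:traps}, and we take $c=0$. In the non-PV case, we subtract the largest possible multiple of $\kappa_0$. We may then assume that $\kappa$ is reduced and $\alpha>0$, and have to prove the claim with $c=0$.

Fix a complex number $\theta\ne0$. A \emph{witness} consists of tilings $S,S'\in Y$ and an element $(t,\chi)\in\cS$ such that
\begin{equation}\label{eq:witness}
   \langle\chi\,\xi_{S'}(J-t),\xi_S(J)\rangle=\theta\,|J|
   \qquad\text{for every bounded interval } J .
\end{equation}
Along with $(S,S',t,\chi)$, both
\begin{equation}\label{eq:moves}
   (\varrho S,\varrho S',\lambda t,D\chi D^{-1})\qquad\text{and}\qquad
   (S-z,\,S'-z',\,t+z'-z,\,\tau_{z'-z}\chi)
\end{equation}
are witnesses for $z,z'\in\vG$, with the same value of $N$. If $J-t$ is the support of a tile of $S'$ of type $b$, the Cauchy--Schwarz inequality in \eqref{eq:witness} gives $\|\chi\xi_{e_b}\|^2\ge|\theta|^2\ell_b/\alpha$. So every witness has $N(\chi)\ge\eps:=|\theta|^2/\alpha$. Let $\delta$ be the corresponding number from Lemma~\ref{lem:discrete}.

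Let $\Delta_\rho$ be the set of all $t$ that occur in a witness with $N(\chi)\le\rho$ for which there are letters $a,b$ such that $e_a\in S$, $e_b\in S'$, and the closures of $I_{e_a}$ and $I_{e_b}+t$ meet. These witnesses form a compact set, because $N$ is weakly lower semi-continuous. If $t$ is an accumulation point of $\Delta_\rho$, we thus find convergent witnesses with $(t_i,\chi_i)\to(t,\chi)$ and $t_i\ne t$. Weak convergence and Lemma~\ref{lem:discrete} give
\[
   \rho\ge N(\chi_i)=N(\chi)+N(\chi_i-\chi)+o(1)\ge N(\chi)+\delta+o(1).
\]
Hence all accumulation points of $\Delta_\rho$ lie in $\Delta_{\rho-\delta}$.

Suppose that $\Delta_{\rho-\delta}$ is finite, and take a witness with $N(\chi)\le\rho$. By \eqref{eq:moves}, the overlaps between $S$ and $S'+t$ and all their descendants have the form $[e_a,e_b+t']$ with $t'\in\Delta_\rho$. They are tame by Lemma~\ref{lem:expand}. By Lemma~\ref{lem:tame}, those of length at least $\ell_*/3$ lie in a finite set that does not depend on the witness. Finite local complexity now shows that $\Delta_\rho$ is finite. Since $\Delta_\rho$ is empty for $\rho<\eps$, induction shows that $\Delta_\alpha$ is finite.

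Finally, let $x$ be an interior point of $I_e\cap I_{e'}$ that is a Lebesgue point of $y\mapsto K_y(e,e')$ with a non-zero value, and use this value as $\theta$. Choose $S,S'\in Y$ with $e\in S$ and $e'\in S'$. Write $e^m(x)=e_{a_m}+z_m$ and $e'^m(x)=e_{b_m}+z_m'$, and put $t_m=z_m'-z_m$. For the quadruple $(\varrho^mS-z_m,\,\varrho^mS'-z_m',\,t_m,\,\tau_{t_m})$ and large $m$, the left-hand side of \eqref{eq:witness} equals
\[
   \lambda^m\int_{\lambda^{-m}(J+z_m)}K_y(e,e')\dd y .
\]
This tends to $\theta|J|$, as the interval of integration lies within $O(\lambda^{-m})$ of $x$. So every limit of these quadruples is a witness, and all accumulation points of the bounded set $\{t_m\}$ lie in $\Delta_\alpha$. By Lemma~\ref{lem:expand}, the set $\{t_m\}$ is finite, which means $e\sim_xe'$.
\end{proof}

\subsection{A dichotomy}

We call a kernel \emph{principal} if there are $c,\beta\ge0$ with $c+\beta>0$ and a constant $C$ such that the function
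\[
   K^+_x(e,e')=\begin{cases}c+\beta,&\text{if } e\sim_xe',\\ c,&\text{otherwise},\end{cases}
\]
has the following two properties on $E_x$ for almost every $x$:
\begin{equation}\label{eq:principal}
   K_x-K_x^+\ \text{ is positive semi-definite},\qquad
   |K_x(e,e')|\le C\,K_x^+(e,e').
\end{equation}
We call it \emph{balanced} if $\xi_\sigma(J_\sigma)=0$ for every stack $\sigma$. For the Thue--Morse rule, the two types correspond to the even and the odd sector under the bar swap of \cite{BG}.

\begin{prop}\label{prop:dichotomy}
Every kernel is principal or balanced.
\end{prop}

\begin{proof}
Take $c$ from Proposition~\ref{prop:rigid}. As a function on pairs of germs, $K_x-c$ is positive semi-definite and block diagonal, with one block for each cluster.

Consider the pairs $(e,x)$ with $e\in E_x$, modulo $\vG$, with the measure $v_a\dd x$ on the tiles of type $a$. The map $(e,x)\mapsto(e^1(x),\lambda x)$ preserves this measure. It is a Markov shift with a primitive matrix, hence ergodic. It sends distinct germs of a cluster to distinct germs of a cluster, so the size of the cluster of $e$ does not decrease along orbits. This size is therefore almost surely constant, and the existence of stacks shows that the constant is $r$. Thus clusters are almost surely mapped onto clusters. By \eqref{eq:density}, the sum of $K_x(e,g)-c$ over the germs $g$ in the cluster of $e$ is an invariant function. It is constant, say $r\beta$.

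Each block thus has the eigenvector $(1,\dots,1)$ with eigenvalue $r\beta$. Consequently, $\beta\ge0$, and the block remains positive semi-definite when $\beta$ is subtracted from all its entries. If $c+\beta>0$, this gives \eqref{eq:principal} with $C=\alpha/(c+\beta)$. If $c=\beta=0$, every stack $\sigma$ satisfies
\[
   \|\xi_\sigma(J_\sigma)\|^2=\int_{J_\sigma}\ \sum_{e,e'\in\sigma}K_x(e,e')\dd x=0 .
   \qedhere
\]
\end{proof}

\section{Spectral structure}\label{sec:spec}

\subsection{The kernel of an observable}

Fix admissible lengths, and let $T_s\in\Omega_s$ be obtained from $T$ by applying $s$ to all vertices. Its level-$m$ supertiles are indexed by the tiles $(a,y)\in T$, and start at $s(\lambda^my)$. Those of type $a$ have density $\lambda^{-m}v_a$.

For $f\in L^2(\Omega_s)$, let $f_m$ be the conditional expectation of $f$, given the type and the position of the level-$m$ supertile at the origin. These $\sigma$-algebras increase and generate, so $f_m\to f$ in $L^2$. Let $F_a^m$ be the profile of $f_m$ along a supertile of type $a$, viewed as a function on $\RR$ with support in $[0,s(\lambda^m\ell_a))$. For $e=(a,y)\in E$, put $F_e^m(x)=F_a^m(x-s(\lambda^my))$, so that $f_m(T_s-x)=\sum_{e\in T}F_e^m(x)$. With a fixed Banach limit $\LIM$ in $m$, we define
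\[
   \kappa_f(e,e')=\LIM\ \lambda^{-m}\langle F_e^m,F_{e'}^m\rangle_{L^2(\RR)} .
\]

\begin{lemma}
The function $\kappa_f$ is a kernel, with $\alpha=\|f\|^2$.
\end{lemma}

\begin{proof}
The identity $\sum_a\lambda^{-m}v_a\|F_a^m\|^2=\|f_m\|^2$ shows that the sequences are bounded, and it gives the value of $\alpha$. Positivity and invariance are clear. If $I_e$ and $I_{e'}$ are adjacent, so are the intervals that carry $F_e^m$ and $F_{e'}^m$. If they have positive distance, the latter intervals are eventually disjoint by \eqref{eq:scale}. Finally,
\[
   \lambda^{-m}\Bigl\|F_e^{m+1}-\sum_{c\in\varrho e}F_c^m\Bigr\|^2
   \le C\|f_{m+1}-f_m\|^2\longrightarrow0 ,
\]
so \eqref{eq:reno} follows from the shift invariance of $\LIM$.
\end{proof}

Let $R=\CC[\vG]$ be the group ring, which is an integral domain contained in $\ell^1(\vG)$. We denote its standard basis elements by $\tau_z$, too. The finite formal sums of tiles from $E$ form a free $R$-module with basis $(e_a)$. A matrix $G\in\Mat(n,\ell^1(\vG))$ acts by $Ge_b=\sum_aG_{ab}e_a$, and it sends $T$ to a formal sum $GT$ with coefficients $(GT)_e$. We say that $G$ has \emph{width at most $q$} if it is the product of an $n\times q$ matrix and a $q\times n$ matrix over $\ell^1(\vG)$. For $q=0$, this means $G=0$.

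For $p\in\ell^1(\vG)$, put $p_m(U)=\sum_zp(z)U_{s(\lambda^mz)}$. For $\varPhi\in L^2(\RR)$ with compact support, let $L_b^m\varPhi\in L^2(\Omega_s)$ be the locally defined function with
\[
   L_b^m\varPhi\,(T_s-x)=\sum_{z:\ e_b+z\in T}\varPhi\bigl(x-s(\lambda^mz)\bigr).
\]
Up to a translation, it arises by convolving $\varPhi$ with the Dirac comb of the level-$m$ supertiles of type $b$. Commutativity of convolution gives
\begin{equation}\label{eq:comb}
   \widehat\varPsi(U)\,L_b^m\varPhi=\widehat\varPhi(U)\,L_b^m\varPsi,
   \qquad\text{where }\ \widehat\varPhi(U)=\int\varPhi(t)\,U_t\dd t .
\end{equation}
From now on, let $\varPsi(x)=\ee^{-x}1_{[0,1]}(x)$. Its Fourier transform has no real zeros, so $\widehat\varPsi(U)$ is injective. Define
\[
   f_m^G=\sum_{a,b}(G_{ab})_m(U)\,L_b^mF_{e_a}^m ,
   \qquad\text{so that}\quad
   f_m^G(T_s-x)=\sum_{e\in E}(GT)_eF_e^m(x).
\]
In particular, $f_m^{pI}=p_m(U)f_m$ for the identity matrix $I$. For any kernel, let $Q(G)$ be the mean over $x\in\RR$ of
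\[
   q_G(x)=\sum_{e,e'\in E_x}(GT)_e\,\overline{(GT)_{e'}}\,K_x(e,e')\;\ge\;0 .
\]

\begin{lemma}\label{lem:Q}
The mean $Q(G)$ exists. For the kernel $\kappa_f$, one has $\LIM\|f_m^G\|^2=Q(G)$.
\end{lemma}

\begin{proof}
First, let $G$ have entries in $R$. Then $GT$ is supported on finitely many translates of $T$, and its coefficients are locally determined by $T$. So its pair correlation coefficients
\[
   \nu^G(e,e')=\lim_{L\to\infty}\frac1{2L}\sum_{z\in\vG,\ |z|\le L}
   (GT)_{e+z}\,\overline{(GT)_{e'+z}}
\]
exist. Expanding the squares and summing over pairs modulo $\vG$, we get
\[
   Q(G)=\sum\nu^G(e,e')\,\kappa(e,e'),\qquad
   \|f_m^G\|^2=\sum\nu^G(e,e')\,\lambda^{-m}\langle F_e^m,F_{e'}^m\rangle .
\]
Level-$m$ supertiles have lengths comparable to $\lambda^m$, so the non-zero terms lie in a finite set that does not depend on $m$. This proves the claim for such $G$. The general case follows by approximation in $\ell^1$, since $\|f_m^G\|\le C\|G\|_1\|f\|$ and $\sum_{e\in E_x}|(GT)_e|\le C\|G\|_1$ hold uniformly in $m$ and $x$.
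\end{proof}

By the kernel of a frame, we mean the sum of the kernels of its members.

\begin{lemma}\label{lem:test}
Consider the kernel of a $k$-frame. If $p\in\ell^1(\vG)$ and $G$ has width at most $q$, then
\[
   Q(pI-G)\;\ge\;\Bigl(1-\frac qk\Bigr)Q(pI).
\]
\end{lemma}

\begin{proof}
Write $G_{ab}=\sum_{j\le q}G'_{aj}G''_{jb}$, fix $m$, and put $\tilde L_j=\sum_b(G''_{jb})_m(U)L_b^m$. The operators $\tilde L_j$ also satisfy \eqref{eq:comb}. Since $\widehat\varPsi(U)$ is injective and commutes with the projection onto any invariant subspace, each $\tilde L_j\varPhi$ lies in the cyclic subspace of $\tilde L_j\varPsi$. Therefore
\[
   f_m^G=\sum_{a,j}(G'_{aj})_m(U)\,\tilde L_jF^m_{e_a}
\]
lies in a sum of $q$ cyclic subspaces that does not depend on $f$. Apply Lemma~\ref{lem:chacon} to the vectors $p_m(U)f$, where $f$ runs through the frame. As $\|p_m(U)f-f_m^{pI}\|\to0$, the claim follows from Lemma~\ref{lem:Q}.
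\end{proof}

\subsection{The two cases}

For a principal kernel, a slowly varying average makes the combs of all tile types nearly proportional.

\begin{prop}\label{prop:principal}
If the kernel of a $k$-frame is principal, then $k=1$, and the spectral measure of the frame is not absolutely continuous.
\end{prop}

\begin{proof}
Fix a norm $\|\cdot\|$ on $\QQ(\lambda)\otimes\RR\simeq\RR^d$, and let $p(z)=\ee^{-\delta\|z\|}$ with $\delta>0$. This function is summable over $\vG$. The coefficient of $e_a+z$ in $pT$ is
\[
   w_a(z)=\sum_{y:\ e_a+y\in T}p(z-y)>0 .
\]
Cut $T$ into blocks of $L$ consecutive tiles. Within a block, the numbers $y$ differ by $O(L)$ in norm, so $p(z-y)$ varies by a factor $\ee^{O(\delta L)}$, uniformly in $z$. As $L\to\infty$, the ratio of the numbers of tiles of types $a$ and $b$ in a block tends to $v_a/v_b$, uniformly in the block. Fix a letter $b$ and $\eps>0$. Choosing first $L$ large and then $\delta$ small, we obtain
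\[
   \Bigl|w_a(z)-\frac{v_a}{v_b}\,w_b(z)\Bigr|\le\eps\,w_a(z)
   \qquad\text{for all } a \text{ and all } z\in\vG .
\]
Define $G$ by $Ge_b=p\sum_a(v_a/v_b)e_a$ and $Ge_a=0$ for $a\ne b$. It has width at most $1$, and the last inequality says $|(pT-GT)_e|\le\eps(pT)_e$ for all $e\in E$. The two properties in \eqref{eq:principal} now give
\[
   q_{pI-G}(x)\le C\eps^2\sum_{e,e'\in E_x}(pT)_e(pT)_{e'}K_x^+(e,e')
   \le C\eps^2q_{pI}(x).
\]
Moreover, every non-negative $p\in\ell^1(\vG)$ satisfies
\begin{equation}\label{eq:diag}
   q_{pI}(x)\ge(c+\beta)\,(pT)_e^2 ,
\end{equation}
where $e$ is the tile of $T$ that contains $x$. For our choice of $p$, we have $(pT)_e\ge1$ on $T$, so $Q(pI)>0$. Lemma~\ref{lem:test} yields $1-1/k\le C\eps^2$ for every $\eps>0$, whence $k=1$.

The second claim is a variant of the non-mixing argument of Dekking and Keane \cite{DK}. Take a return vector $z\ne0$, and let $\vartheta>0$ be the proportion of the line that is covered by common tiles of $T$ and $T+z$. By inflation, the corresponding proportion for $\lambda^jz$ is at least $\vartheta$. For $p=\sum_{j=1}^L\tau_{\lambda^jz}$, Eq.~\eqref{eq:diag} and the Cauchy--Schwarz inequality give $Q(pI)\ge(c+\beta)\vartheta^2L^2$. If the spectral measure were absolutely continuous, Eq.~\eqref{eq:scale}, Lemma~\ref{lem:Q} and the Riemann--Lebesgue lemma would give $Q(pI)=L$. This is impossible for large $L$.
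\end{proof}

For a balanced kernel, each return of a stack provides a linear relation.

\begin{prop}\label{prop:balanced}
If the kernel of a $k$-frame is balanced, then $k\le n-d$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:nonzero}
   Q(pI)>0\qquad\text{for all } p\in R\setminus\{0\}.
\end{equation}
Write $p=\sum_ip_i\tau_{y_i}$ with $y_0<\dots<y_l$ and all $p_i\ne0$, and suppose $Q(pI)=0$. The function $q_{pI}\ge0$ is locally determined by $T$, so it vanishes almost everywhere. This means $\xi_{pT}(J)=0$ for all $J$. For a return vector $z$, put $\zeta(J)=\xi_T(J)-\xi_{T+\lambda^jz}(J)$. Then
\[
   \sum_ip_i\,\tau_{y_i}\zeta(J-y_i)=0\qquad\text{for all bounded intervals } J .
\]
For large $j$, the vector measure $\zeta$ vanishes on an interval longer than $y_l-y_0$. By solving the last equation for its first or its last term, we can repeatedly extend this interval by a fixed amount in either direction. So $\zeta=0$. Applying $D^{-j}$, we get $\xi_T(J)=\xi_{T+z}(J)$ for all return vectors, hence for all $z\in\vG$. Thus $\kappa=\alpha\kappa_0$ with $\alpha=k>0$, which is not balanced. This proves \eqref{eq:nonzero}.

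Next, take $\sigma$, $\sigma_0$, $j$ and $z_1,\dots,z_d$ from Lemma~\ref{lem:returns}. Each of the $r$ patches $\varrho^je$ with $e\in\sigma$ contributes one tile to $\sigma_0$ and one tile to $\sigma_0+z_i$. Take all its tiles from the former (included) to the latter (excluded), and let $c_i$ be the formal sum of these tiles over the $r$ patches. Choose $x_0\in J_{\sigma_0}$, and put $\eta=P\bigl((-\infty,x_0)\bigr)\xi_{\sigma_0}$. Then
\[
   \xi_{c_i}=\eta+\sum_{e\in\sigma}\xi_{\varrho^je}\bigl([x_0,x_0+z_i)\bigr)-\tau_{z_i}\eta .
\]
The sum in the middle is a restriction of $\lambda^{j/2}D^j\xi_\sigma(J_\sigma)=0$. Hence
\begin{equation}\label{eq:relation}
   \xi_{c_i}=(1-\tau_{z_i})\,\eta\qquad\text{for } 1\le i\le d .
\end{equation}

Choose a representative of each coset of $\vG$ in $\QQ(\lambda)$, and write $\langle y\rangle=\tau_z$ when $y-z$ is the representative of $y$. For $e=(a,y)$, set $\partial e=\langle y\rangle-\langle y+\ell_a\rangle$. This defines an $R$-linear map with values in $R$. By telescoping, $\partial T=0$ and
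\begin{equation}\label{eq:boundary}
   \partial c_i=(1-\tau_{z_i})V,\qquad\text{where }\ V=\sum_{(a,y)\in\sigma_0}\langle y\rangle\ne0 .
\end{equation}
Define $\varTheta\in\Mat(n,R)$ by $\varTheta c=(1-\tau_{z_1})Vc-(\partial c)\,c_1$. Equations \eqref{eq:relation} and \eqref{eq:boundary} give
\begin{equation}\label{eq:theta}
   \xi_{\varTheta c_i}=0\quad\text{for } 1\le i\le d,
   \qquad\text{and}\qquad \varTheta T=(1-\tau_{z_1})V\,T .
\end{equation}

The tiles of $c_i$ have total length $rz_i$. As the $z_i$ are rationally independent, the integer vectors that count the tile types in $c_1,\dots,c_d$ are linearly independent. We can thus complete $c_1,\dots,c_d$ by $n-d$ of the $e_a$ to the columns of a matrix $B\in\Mat(n,R)$ that becomes invertible when each $\tau_z$ is replaced by $1$. In particular, $\det B\ne0$. Let $\varPi$ be the projection onto the last $n-d$ coordinates, and put
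\[
   p=(1-\tau_{z_1})\,V\det B\ne0,\qquad G=\varTheta B\,\varPi\adj(B).
\]
Then $G$ has width at most $n-d$. Since $B\adj(B)=(\det B)I$, Eq.~\eqref{eq:theta} shows
\[
   (pI-G)T=\varTheta B\,(I-\varPi)\adj(B)\,T .
\]
The right-hand side is a locally finite linear combination of translates of $\varTheta c_1,\dots,\varTheta c_d$. By \eqref{eq:theta}, we conclude $Q(pI-G)=0$. Together with \eqref{eq:nonzero}, Lemma~\ref{lem:test} gives $k\le n-d$.
\end{proof}

\subsection{Multiplicity and diffraction}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\varrho$ be a primitive aperiodic substitution on $n$ letters whose inflation multiplier has degree $d$. For the natural tile lengths, and more generally for all admissible lengths, the translation action on $L^2(\Omega_s)$ has spectral multiplicity at most $\max(1,n-d)$. Its absolutely continuous part has multiplicity at most $n-d$.
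\end{theorem}

\begin{proof}
By Proposition~\ref{prop:dichotomy}, the kernel of a $k$-frame is principal or balanced. In the first case, Proposition~\ref{prop:principal} shows that $k=1$ and that the frame does not lie in the absolutely continuous subspace. In the second, Proposition~\ref{prop:balanced} gives $k\le n-d$.
\end{proof}

\begin{coro}\label{coro:irred}
Let $\varrho$ be a primitive substitution on at least two letters whose characteristic polynomial is irreducible over $\QQ$. Then its subshift has simple and singular spectrum, and so has its tiling flow for every choice of positive tile lengths.
\end{coro}

\begin{proof}
Here, $\lambda$ is irrational, so $\varrho$ is aperiodic. Also, $n=d$, and all lengths are admissible. For unit lengths, the flow is the standard suspension of the subshift. Its spectral type and multiplicity function are the periodic extensions of those of the subshift.
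\end{proof}

For $h\in\CC^n$, let $\widehat\gamma_h$ be the diffraction measure of the Dirac comb with weight $h_a$ at the left endpoints of the tiles of type $a$. Convolving this comb with test functions defines Dworkin's isometry $L^2(\RR,\widehat\gamma_h)\to L^2(\Omega_s)$, which turns multiplication by characters into translation \cite{Dw,DM}.

\begin{coro}\label{coro:dworkin}
Let $\varrho$ be as in Corollary~$\ref{coro:irred}$, with arbitrary tile lengths. For Lebesgue-almost every $h\in\CC^n$, the range of Dworkin's isometry contains the orthogonal complement of the eigenfunctions. If the lengths are natural and $\lambda$ is not a PV number, the isometry is onto for almost every $h$, so that
\[
   L^2(\Omega)\simeq L^2(\RR,\widehat\gamma_h).
\]
\end{coro}

\begin{proof}
By Corollary~\ref{coro:irred}, we may identify $L^2(\Omega_s)$ with a scalar space $L^2(\RR,\mu)$ on which $U_t$ multiplies by $\ee^{-2\pi\mathrm{i}kt}$. We translate each $L_a^m$ so that it refers to the left endpoints of the supertiles. By \eqref{eq:comb}, there are measurable functions $A_a^m$ with $L_a^m\varPhi=\widehat\varPhi A_a^m$. Decomposing supertiles into tiles gives $A^0(k)=B^{(m)}(k)A^m(k)$, where $B^{(m)}$ is a matrix of exponential polynomials with $B^{(m)}(0)=M^m$. As $\det M\ne0$, all $B^{(m)}(k)$ are invertible outside a countable set.

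The functions $L_a^m\varPhi$ span a dense subspace. So the vector $A^0(k)$ is non-zero almost everywhere for the continuous part of $\mu$. By Fubini's theorem, the same holds for $\sum_ah_aA_a^0(k)$, for almost every $h$. The range of the isometry consists of all functions that vanish where this sum does, which proves the first claim. For natural lengths and non-PV $\lambda$, the only eigenfunctions are the constants \cite{Sol}, and these lie in the range when $\sum_ah_av_a\ne0$.
\end{proof}

For reducible rules, higher multiplicity can only arise through a finite extension. The relation used below is a version of the global shadowing relation of Barge and Gambaudo \cite{BaGa}, who construct finite-to-one quotients in the unimodular hyperbolic case.

\begin{theorem}\label{thm:factor}
Let $\varrho$ be primitive and aperiodic, with an arbitrary multiplier.
\begin{enumerate}
\item If $\varrho$ has overlap coincidence, the spectrum is simple and singular for all admissible lengths.
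\item For natural lengths, there always is a continuous factor map of flows $\Omega\to\Omega'$, with fibres of bounded finite cardinality, such that $\Omega'$ has simple and singular spectrum.
\end{enumerate}
\end{theorem}

\begin{proof}
If $r=1$, stacks are single tiles, and no non-zero kernel is balanced. So (1) follows from Propositions~\ref{prop:dichotomy} and \ref{prop:principal}.

For (2), write $S\equiv S'$ if the overlaps between $\varrho^jS$ and $\varrho^jS'$, for all $j\in\ZZ$ together, form a finite set and can be represented by tiles from $E$. This is a translation invariant equivalence relation on $\Omega$. The overlaps of all equivalent pairs lie in one finite set. In the non-PV case, this follows from Lemma~\ref{lem:tame}, as they are tame. In the PV case, each of them has an infinite line of ancestors within a finite set, so the contraction argument of Lemma~\ref{lem:traps} bounds its conjugates by a universal constant.

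The relation is therefore closed. Moreover, given $S$ and $j$, there are boundedly many possibilities for the tile of $\varrho^{-j}S'$ at the origin and its two neighbours. These determine $S'$ on $(-\lambda^j\ell_*,\lambda^j\ell_*)$. So the classes have bounded cardinality, and we let $\Omega'$ be the quotient.

Let $[e,e']$ belong to a trap. Some inflation of this overlap contains a translate of the pair $(e,e')$ in its interior. Iterating this inflation about the corresponding fixed point, we obtain tilings $S\ni e$ and $S'\ni e'$ with $S\equiv S'$. If $f$ is a continuous function on $\Omega'$, lifted to $\Omega$, then $f(\varrho^mS-x)=f(\varrho^mS'-x)$ for all $m$ and $x$. By uniform continuity, this function is close to both $F_e^m(x)$ and $F_{e'}^m(x)$ when $x$ lies in $\lambda^m(I_e\cap I_{e'})$ and far from its endpoints. Unique ergodicity gives
\[
   \kappa_f(e,e')=\|f\|^2\,|I_e\cap I_{e'}| ,
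\]
and this extends to all $f\in L^2(\Omega')$ by continuity. Since $|K_x|\le\|f\|^2$, the density equals $\|f\|^2$ almost everywhere on each overlap in a trap. The kernel of a frame in $L^2(\Omega')$ is thus not balanced, and we conclude as in (1).
\end{proof}

\begin{remark}
Corollary~\ref{coro:irred} requires no computation beyond the characteristic polynomial. It applies, for example, to the non-PV rules $0\mapsto0^m1$, $1\mapsto012$, $2\mapsto1$ with $m\ge3$, for which singularity was obtained in \cite{BS22} when $m\ge12$. It also covers every self-similar interval exchange whose renormalisation matrix is primitive with irreducible characteristic polynomial. In all such cases, the proof of Corollary~\ref{coro:dworkin} shows that the Fourier transforms of the pair correlation measures have a density matrix of rank one. This extends the vanishing of the determinant of the Fibonacci intensity matrix, observed in \cite{BG}, to singular continuous diffraction.
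\end{remark}

\begin{remark}
If $\lambda$ has no conjugate on the unit circle, overlap coincidence can be decided by a finite search. Indeed, along a cycle of steps \eqref{eq:child}, every conjugate satisfies $|t^\star|\le\max_{u\in\Xi}|u^\star|\big/\bigl|1-|\lambda^\star|\bigr|$, which confines all traps to an explicit finite set.
\end{remark}

\begin{remark}
The bound $n-d$ can be attained with $n-d>1$. For the rule $a\mapsto a\,(a+1)\,a$ on $\ZZ/3\ZZ$, one has $n-d=2$. The two non-trivial characters of the letter at the origin have the same spectral measure, by reflection symmetry. Their cyclic subspaces are orthogonal, because they lie in different eigenspaces of the symmetry $a\mapsto a+1$. In general, our results leave the exact multiplicity open when $r\geq2$ and $n-d\ge2$. For reducible rules, they also do not cover lengths that break a rational relation between the natural ones.
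\end{remark}

\begin{thebibliography}{99}

\bibitem{ABBLS}
S.~Akiyama, M.~Barge, V.~Berth\'e, J.-Y.~Lee and A.~Siegel,
On the Pisot substitution conjecture, in: \emph{Mathematics of Aperiodic Order},
Birkh\"auser, Basel (2015), pp.~33--72.

\bibitem{BFGR}
M.~Baake, N.P.~Frank, U.~Grimm and E.A.~Robinson,
Geometric properties of a binary non-Pisot inflation and absence of absolutely continuous diffraction,
\emph{Studia Math.} \textbf{247} (2019), 109--154.

\bibitem{BG}
M.~Baake and F.~G\"ahler,
Pair correlations of aperiodic inflation rules via renormalisation: Some interesting examples,
\emph{Topology Appl.} \textbf{205} (2016), 4--27; arXiv:1511.00885.

\bibitem{BGM}
M.~Baake, F.~G\"ahler and N.~Ma\~nibo,
Renormalisation of pair correlation measures for primitive inflation rules and absence of absolutely continuous diffraction,
\emph{Commun. Math. Phys.} \textbf{370} (2019), 591--635.

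\bibitem{TAO}
M.~Baake and U.~Grimm,
\emph{Aperiodic Order. Vol.~1: A Mathematical Invitation},
Cambridge University Press, Cambridge (2013).

\bibitem{BLvE}
M.~Baake, D.~Lenz and A.~van Enter,
Dynamical versus diffraction spectrum for structures with finite local complexity,
\emph{Ergodic Theory Dynam. Systems} \textbf{35} (2015), 2017--2043.

\bibitem{Barge}
M.~Barge,
Factors of Pisot tiling spaces and the coincidence rank conjecture,
\emph{Bull. Soc. Math. France} \textbf{143} (2015), 357--381.

\bibitem{BaGa}
M.~Barge and J.-M.~Gambaudo,
Geometric realization for substitution tilings,
\emph{Ergodic Theory Dynam. Systems} \textbf{34} (2014), 457--482.

\bibitem{BK}
M.~Barge and J.~Kwapisz,
Geometric theory of unimodular Pisot substitutions,
\emph{Amer. J. Math.} \textbf{128} (2006), 1219--1282.

\bibitem{Bart}
A.~Bartlett,
Spectral theory of $\ZZ^d$ substitutions,
\emph{Ergodic Theory Dynam. Systems} \textbf{38} (2018), 1289--1341.

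\bibitem{BS20}
A.I.~Bufetov and B.~Solomyak,
A spectral cocycle for substitution systems and translation flows,
\emph{J. Anal. Math.} \textbf{141} (2020), 165--205.

\bibitem{BS22}
A.I.~Bufetov and B.~Solomyak,
On substitution automorphisms with pure singular spectrum,
arXiv:2003.11287.

\bibitem{BS23}
A.I.~Bufetov and B.~Solomyak,
Self-similarity and spectral theory: on the spectrum of substitutions,
\emph{St. Petersburg Math. J.} \textbf{34} (2023), 313--346.

\bibitem{Chacon}
R.V.~Chacon,
Approximation and spectral multiplicity, in: \emph{Contributions to Ergodic Theory and Probability},
Lecture Notes in Math.~160, Springer, Berlin (1970), pp.~18--27.

\bibitem{Dek}
F.M.~Dekking,
The spectrum of dynamical systems arising from substitutions of constant length,
\emph{Z. Wahrsch. Verw. Gebiete} \textbf{41} (1978), 221--239.

\bibitem{DK}
F.M.~Dekking and M.~Keane,
Mixing properties of substitutions,
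\emph{Z. Wahrsch. Verw. Gebiete} \textbf{42} (1978), 23--33.

\bibitem{dJ}
A.~del Junco,
A transformation with simple spectrum which is not rank one,
\emph{Canad. J. Math.} \textbf{29} (1977), 655--663.

\bibitem{DM}
X.~Deng and R.V.~Moody,
Dworkin's argument revisited: point processes, dynamics, diffraction, and correlations,
\emph{J. Geom. Phys.} \textbf{58} (2008), 506--541.

\bibitem{Dw}
S.~Dworkin,
Spectral theory and X-ray diffraction,
\emph{J. Math. Phys.} \textbf{34} (1993), 2965--2967.

\bibitem{Mosse}
B.~Moss\'e,
Reconnaissabilit\'e des substitutions et complexit\'e des suites automatiques,
\emph{Bull. Soc. Math. France} \textbf{124} (1996), 329--346.

\bibitem{Os}
V.I.~Oseledets,
On the spectrum of ergodic automorphisms,
\emph{Dokl. Akad. Nauk SSSR} \textbf{168} (1966), 1009--1011.

\bibitem{Q}
M.~Queff\'elec,
\emph{Substitution Dynamical Systems --- Spectral Analysis}, 2nd ed.,
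Lecture Notes in Math.~1294, Springer, Berlin (2010).

\bibitem{RS}
H.~Rajabzadeh and P.~Safaee,
Twisted cocycle for interval exchange transformations: Invariant structures and Lyapunov spectrum,
arXiv:2501.16824.

\bibitem{Salem}
R.~Salem,
\emph{Algebraic Numbers and Fourier Analysis},
Heath, Boston (1963).

\bibitem{Sol}
B.~Solomyak,
Dynamics of self-similar tilings,
\emph{Ergodic Theory Dynam. Systems} \textbf{17} (1997), 695--738.

\end{thebibliography}

\end{document}
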